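\documentclass[a4paper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{rem}[defi]{Remark}
\numberwithin{equation}{section}
\newcommand\calb{\mathcal{B}}
\newcommand\cald{\mathcal{D}}
\newcommand\cale{\mathcal{E}}
\newcommand\one{\mathbf{1}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}

\title{Density of the quantum representations of mapping class groups for simple unitary modular categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

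\begin{document}
\maketitle

\begin{abstract}
Let $\calb$ be a simple unitary modular category. For every sufficiently large genus, we determine the semisimple part of the closed image of the mapping class group on the primitive part of the Reshetikhin--Turaev representation of $\calb$. It is the full product of classical groups allowed by the unitary and antiunitary symmetries of $\calb$. In large genus, this extends the density theorem of Larsen and Wang from $SO(3)$ at prime levels to all simple unitary modular categories. We deduce density theorems for quantum groups of higher rank and a generalization of the Gaussian law of Dunfield and Wong for quantum invariants of random 3-manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

A unitary modular category $\calb$ assigns to a closed oriented surface of genus $g$ a Hilbert space $V_g(\calb)$ with a projective unitary action of the mapping class group $\Mod_g$ \cite{Tu}. A basic problem about these \emph{quantum representations} is to find the closure of the image. The closure controls the distribution of the Reshetikhin--Turaev invariants of 3-manifolds. For the category of an affine Lie algebra, it is the monodromy group of the bundle of conformal blocks.

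The problem is well understood for $SU(2)$ and $SO(3)$ at prime levels. There Roberts proved irreducibility \cite{Ro}, and Funar showed that the images are infinite apart from a few small levels \cite{Fu}. Following the work of Freedman, Larsen and Wang on braid groups \cite{FLW}, Larsen and Wang \cite{LW} proved that the $SO(3)$ representation at a prime level $r\ge5$ has dense image in the projective unitary group for $g\ge2$. Dunfield and Wong \cite{DW} deduced that the corresponding invariant of a random 3-manifold is Gaussian. In the opposite direction, Li and Ruan \cite{LiR} recently showed that the images are finite for weakly group-theoretical categories. The density proof rests on special features of $SO(3)$ at prime levels. To our knowledge, the problem for closed surfaces has remained open for quantum groups of higher rank at general levels, and no density theorem has been available for an abstract class of modular categories.

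Density can fail for two evident reasons, which are related to the reducibility results of Andersen and Fjelstad \cite{AF} and of Romaidis and Runkel \cite{RR}. First, a connected \'etale algebra $A\neq\one$ in $\calb$ gives a map $V_g(\calb)\to V_g(\calb_A^0)$ with invariant kernel, where $\calb^0_A$ is the category of local modules. We call the intersection $P_g$ of these kernels the \emph{primitive part}. Second, the linear and conjugate-linear braided autoequivalences of $\calb$ act on $P_g$ and commute with $\Mod_g$. Hence the closed image $G_g\subset U(P_g)$ lies in their centralizer $C_g$.

In this article we show that, when $\calb$ is simple and the genus is large, there is no further obstruction. Our main result (Theorem \ref{thm_main}) states that
\[
[C_g^\circ,C_g^\circ]\subset G_g\subset C_g ,
\]
where ${}^\circ$ denotes the identity component. The group on the left is an explicit product of special unitary, special orthogonal and symplectic groups, and $\dim P_g/\dim V_g(\calb)\to1$. Different simple categories have independent images (Theorem \ref{thm_joint}). We apply the result to quantum groups (Corollary \ref{cor_wzw}) and to random 3-manifolds (Corollary \ref{cor_gauss}). Our proof gives no explicit bound on the genus, and it says nothing about small genus.

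The proof computes the invariant tensors of $G_g$, in the spirit of Larsen's alternative \cite{Ka}. For this we show that in large genus the invariant functionals on the state space of an anomaly-free unitary modular category are spanned by those of its Lagrangian algebras (Proposition \ref{prop_span}). Statements of this kind appear in the physics literature \cite{DS,Ba}. They have classical counterparts for Weil representations \cite{NRS} and for finite covers of surfaces \cite{DT}, and the algebra that we use is modeled on the ring of components of Ellenberg, Venkatesh and Westerland \cite{EVW}. We exclude finite images by an arithmetic argument, which avoids the classification of finite simple groups used for this purpose in \cite{GT}.

Section \ref{sec_prelim} collects what we need on \'etale algebras and quantum representations. In Section \ref{sec_inv}, we attach a functional to a Lagrangian algebra and prove the spanning statement. In Section \ref{sec_image}, we study the primitive part, prove the density theorem and give the applications.

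\section{Preliminaries}
\label{sec_prelim}

\subsection{\'Etale algebras}

We first fix notation and recall some results on algebras in fusion categories. All categories are over $\mathbb{C}$, and our general reference is \cite{EGNO}.

Let $\cald$ be a unitary modular category. We write $\Irr\cald$ for a set of representatives of its simple objects, and $d_X$ and $\theta_X$ for dimensions and twists. Put
\[
\delta=\delta_\cald=\sqrt{\dim\cald},\qquad \xi(\cald)=\delta^{-1}\sum_{X\in\Irr\cald}d_X^2\theta_X .
\]
We call $\cald$ \emph{anomaly-free} if $\xi(\cald)=1$. The complex conjugate category $\overline{\cald}$ is braided equivalent to the reverse of $\cald$, and $\cald\boxtimes\overline{\cald}$ is anomaly-free.

An algebra $A$ in $\cald$ is \emph{\'etale} if it is commutative and separable, and \emph{connected} if $\dim\Hom(\one,A)=1$. Every \'etale algebra is a direct sum of connected ones, and there are finitely many connected ones up to isomorphism. A connected \'etale algebra $A$ has the following properties, see \cite{KO}, \cite[Section 3]{DMNO} and, for unitarity, \cite{CGGH}.
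\begin{itemize}
\item We have $\theta_A=\id$. The right $A$-modules form a spherical fusion category $\cald_A$ with positive dimensions, and $X\mapsto X\otimes A$ is a pivotal tensor functor.
\item The local modules form a unitary modular category $\cald_A^0$ of dimension $\dim\cald/d_A^2$. In particular $d_A\le\delta$.
\item The connected \'etale algebras in $\cald^0_A$ are the connected \'etale algebras in $\cald$ that contain $A$.
\end{itemize}
The algebra $A$ is \emph{Lagrangian} if $d_A=\delta$, or equivalently if every local module is a multiple of $A$.

\begin{defi}
A unitary modular category $\calb$ is \emph{simple} if it is not pointed and its only fusion subcategories are $\mathrm{Vec}$ and $\calb$. It is \emph{completely anisotropic} if $\one$ is its only connected \'etale algebra.
\end{defi}

A simple category has no nontrivial invertible object. By modularity, its identity functor then has no nontrivial monoidal automorphism.

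The \emph{Longo--Rehren algebra} \cite{LR} is the Lagrangian algebra $\Theta_\cald=\bigoplus_{X\in\Irr\cald}X\boxtimes\overline X$ in $\cald\boxtimes\overline{\cald}$. To describe its product, put $j_W=\sum_{X,v}v^\ast\boxtimes\overline{v^\ast}:W\boxtimes\overline W\to\Theta_\cald$ for $W\in\cald$, where $v$ runs over an orthonormal basis of isometries $X\to W$. The product is determined by $m(j_W\otimes j_{W'})=j_{W\otimes W'}$. Note that
\begin{equation}
\label{eq_j}
j_W(x\boxtimes\overline y)=y^\ast x\qquad(x,y\in\Hom(\one,W)).
\end{equation}

For a fusion subcategory $\cale$, let $A\cap\cale$ denote the largest subobject of $A$ lying in $\cale$.

\begin{thm}[{\cite[Theorem 3.6]{DNO}}]
\label{thm_dno}
Let $A$ be a connected \'etale algebra in $\cald_1\boxtimes\cald_2$. Then $A_i=A\cap\cald_i$ is a connected \'etale algebra for $i=1,2$. There are fusion subcategories $\cale_i\subset(\cald_i)^0_{A_i}$ and a braided equivalence $\phi:\overline{\cale_1}\to\cale_2$ such that $A\cong(\id\boxtimes\phi)(\Theta_{\cale_1})$ as an algebra over $A_1\boxtimes A_2$.
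\end{thm}

\begin{thm}[\cite{CST}]
\label{thm_cst}
An algebra $R$ in a fusion category has a largest nilpotent ideal $N$, and $R/N$ is separable.
\end{thm}

The conclusion in \cite{CST} is that $R/N$ is exact, which is equivalent to separability in a fusion category over $\mathbb{C}$ \cite[Section 2.6]{DSS}. The projection $R\to R/N$ has a section which is an algebra homomorphism. Indeed, as in Wedderburn's principal theorem, the obstruction to lifting a section from $R/N^i$ to $R/N^{i+1}$ is a Hochschild 2-cocycle of $R/N$, and it is a coboundary by separability.

\subsection{Quantum representations}

Next we list the properties of the Reshetikhin--Turaev theory that will be used, see \cite[Chapter IV]{Tu} and \cite{Ly}.

Let $F=\bigoplus_{X\in\Irr\cald}X^\ast\otimes X$ be the coend of $\cald$, with its dinatural morphisms $\iota_X:X^\ast\otimes X\to F$ for $X\in\cald$. Put $u=\iota_\one$, and let $[X]\in\Hom(\one,F)$ be the composite of $\iota_X$ with coevaluation. Let $H_g$ be the standard handlebody, with a marked disc on its boundary. The complement of the disc in the boundary is a surface $\Sigma_{g,1}$, whose mapping class group is denoted by $\Mod_{g,1}$.

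\begin{itemize}
\item[(Q1)] The state space with one marked point colored by $Z$ is $\Hom(Z,F^{\otimes g})$. It is spanned by the ribbon graphs in $H_g$ ending on the marked disc, and $\iota_X$ represents an $X$-colored strand running once through a handle. State spaces are Hilbert spaces, and reflection of cobordisms gives adjoints. The decomposition
\[
V_g(\cald)=\Hom(\one,F^{\otimes g})=\bigoplus_{X_1,\dots,X_g}\Hom(\one,X_1^\ast\otimes X_1\otimes\dots\otimes X_g^\ast\otimes X_g)
\]
is orthogonal. We normalize the inner product so that $\langle x,y\rangle=(\prod_id_{X_i})^{-1}y^\ast x$ on each summand.

\item[(Q2)] The group $\Mod_{g,1}$ acts projectively on $F^{\otimes g}$. The induced actions on state spaces are unitary, and the one on $V_g(\cald)$ factors through $\Mod_g$. If $\cald$ is anomaly-free, the action is linear. In this case the subgroup $\Mod_{g,1}\times\Mod_{h,1}$ acts on $F^{\otimes g}\otimes F^{\otimes h}$ factorwise, and a diffeomorphism of $H_g$ fixing the marked disc acts by transporting ribbon graphs. In particular the braiding of $F^{\otimes g}$ with $F^{\otimes h}$ and the twist of $F^{\otimes g}$ are given by mapping classes.

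\item[(Q3)] The image of $\Mod_g$ is generated by the twists on the legs $X_i$, the twists on the pairs of legs $X_i\otimes X_{i+1}^\ast$, and an operator $S$ on each factor $F$. The operator $S$ and the twist on a leg come from $\Mod_{1,1}$. The morphism $S\iota_X$ is obtained by closing $X^\ast\otimes X$ with a cap and adding a core of the handle, colored by $\delta^{-1}\sum_Yd_YY$, which links the cap once. In particular $Su=\delta^{-1}\sum_Yd_Y[Y]$.

\item[(Q4)] For an oriented simple closed curve $\beta\subset\Sigma_{g,1}$, let $W_X(\beta)$ be the operator which adds $\beta$ with color $X$ and the surface framing. Then $\Pi(\beta)=\delta^{-2}\sum_Xd_XW_X(\beta)$ is an orthogonal projection. For the meridian of the last handle, its image is $\Hom(Z,F^{\otimes(g-1)})\otimes u$.
\end{itemize}

The construction is functorial under unitary braided equivalences, and $V_g(\cald_1\boxtimes\cald_2)=V_g(\cald_1)\otimes V_g(\cald_2)$ and $V_g(\overline\cald)=\overline{V_g(\cald)}$ as projective representations.

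\section{Invariant functionals in large genus}
\label{sec_inv}

The goal of this section is Proposition \ref{prop_span}. For an algebra $A$, we often regard a module map $X\otimes A\to Y\otimes A$ as a morphism $X\to Y\otimes A$. By the universal property of $F$, a morphism $\tau:F\to A$ is the same as a family $t_X\in\End_A(X\otimes A)$ which is natural in $X\in\cald$. The two are related by
\begin{equation}
\label{eq_tau}
\tau\iota_X=(\mathrm{ev}_X\otimes\id_A)(\id_{X^\ast}\otimes t_X).
\end{equation}
We write $\tau^{(g)}:F^{\otimes g}\to A$ for $\tau^{\otimes g}$ followed by multiplication.

\subsection{The functional of a Lagrangian algebra}

Here we put the correlators of a Lagrangian algebra into a form suited to our purpose.

\begin{defi}
Let $L$ be a Lagrangian algebra in $\cald$. Let $q_X\in\End_L(X\otimes L)$ be the projection onto the isotypic component of the unit object $L\in\cald_L$, and let $\tau_L:F\to L$ correspond to $q$. We define
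\[
w_L:V_g(\cald)\to\Hom(\one,L)=\mathbb{C},\qquad w_L(x)=\tau_L^{(g)}x .
\]
\end{defi}

These functionals are natural under braided equivalences, and $w_{L_1\boxtimes L_2}=w_{L_1}\otimes w_{L_2}$. The next lemma is known \cite{KR,FS}. We recall the argument in our notation.

\begin{lem}
\label{lem_invariant}
If $\cald$ is anomaly-free, then $w_L$ is $\Mod_g$-invariant.
\end{lem}

\begin{proof}
We check the generators in (Q3). After applying $-\otimes L$, the functional factors through the projection $q$ on every leg $X_i$ and $X_i^\ast$. Every morphism $f$ from an object $W$ to a multiple of $L$ satisfies $f\theta_W=f$, because $\theta_L=\id$. This gives invariance under both kinds of twists.

Normalize the Frobenius structure of $L$ by $m\Delta=\id$. For simple $Y$, let $b_\alpha:Y\to L$ and $b^\alpha:L\to Y$ be dual bases. Then
\[
d_Yq_Y=d_L\sum_\alpha(b^\alpha\otimes\id)\Delta m(b_\alpha\otimes\id).
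\]
Since $d_L=\delta$, the sum over $Y$ in $\tau_LS\iota_X$ is a single $L$-colored loop, which encircles $X$ and is attached to the outgoing $L$-strand by $\Delta m$. This is the projection of $X\otimes L$ onto its local part \cite[Section 4]{KO}. It equals $q_X$ because $L$ is Lagrangian. Thus $\tau_LS=\tau_L$.
\end{proof}

\begin{lem}
\label{lem_lr}
We have $w_{\Theta_\cald}(x\otimes\overline y)=\langle x,y\rangle$ for $x,y\in V_g(\cald)$.
\end{lem}

\begin{proof}
Let $X,Y\in\Irr\cald$. The projection $q_{X\boxtimes\overline Y}$ vanishes for $X\neq Y$, and its image is one copy of $\Theta_\cald$ for $X=Y$. In the latter case $\tau_{\Theta_\cald}\iota_{X\boxtimes\overline X}$ is a multiple of $m(j_{X^\ast}\otimes j_X)=j_{X^\ast\otimes X}$. Its value on the coevaluation is the trace of the projection, which is $1$. By \eqref{eq_j} the multiple is $d_X^{-1}$. The claim now follows from \eqref{eq_j} and (Q1).
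\end{proof}

\begin{defi}
For a connected \'etale algebra $A$ in $\cald$, we define $\res_A:V_g(\cald)\to V_g(\cald_A^0)$ as follows. Given $x:\one\to\bigotimes_iX_i^\ast\otimes X_i$, apply $-\otimes A$. Project $X_i\otimes A$ onto its largest local summand $M_i$, and $X_i^\ast\otimes A$ onto $M_i^\ast$. Then apply the morphisms $\iota_{M_i}$ into the coend of $\cald_A^0$.
\end{defi}

Note that $\res_\one=\id$ and $\res_{A_1\boxtimes A_2}=\res_{A_1}\otimes\res_{A_2}$.

\begin{lem}
\label{lem_res}
Let $A$ be a connected \'etale algebra in $\cald$.
\begin{enumerate}
\item If $L\supset A$ is Lagrangian and $L_0$ denotes $L$ as an algebra in $\cald_A^0$, then $w_L=w_{L_0}\circ\res_A$.
\item The kernel of $\res_A$ is $\Mod_g$-invariant.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The $A$-module $L$ is local. If $M$ is a simple nonlocal $A$-module, then $\Hom_L(M\otimes_AL,L)=\Hom_A(M,L)=0$. Hence $q_X$ vanishes on the summand of $X\otimes L$ induced from the nonlocal part of $X\otimes A$. On the summand induced from the local part, it is the projection which defines $w_{L_0}$.

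(2) Regard $\Theta_{\cald_A^0}$ as a Lagrangian algebra $L\supset A\boxtimes\overline A$ in $\cald\boxtimes\overline\cald$. By (1) and Lemma \ref{lem_lr}, we have $w_L(x\otimes\overline x)=\lVert\res_Ax\rVert^2$. The left-hand side is invariant by Lemma \ref{lem_invariant}.
\end{proof}

\subsection{The algebra of coinvariants}

Throughout this subsection $\cald$ is anomaly-free. We assemble the coinvariants of all genera into one algebra and recover Lagrangian algebras from it.

Let $R_g$ be the largest quotient of $F^{\otimes g}$ on which $\Mod_{g,1}$ acts trivially. By (Q2), the tensor product induces associative and commutative products $R_g\otimes R_h\to R_{g+h}$. The invariant functionals on $V_g(\cald)$ are the functionals on $\Hom(\one,R_g)$.

\begin{lem}
\label{lem_stable}
Multiplication by $u$ is an epimorphism $R_{g-1}\to R_g$ for $g\ge\dim\cald$.
\end{lem}

\begin{proof}
By unitarity, it suffices to show that an invariant vector $\psi\in\Hom(Z,F^{\otimes g})$ orthogonal to $\Hom(Z,F^{\otimes(g-1)})\otimes u$ is zero. The group $\Mod_{g,1}$ is transitive on nonseparating simple closed curves. So (Q4) gives $\Pi(\beta)\psi=0$ for every such curve $\beta$.

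Regard $H_g$ as a thickened disc with $g$ holes in a horizontal row, whose front face is disjoint from the marked disc. On this face choose a point above the row and a point below it. Join them by vertically monotone arcs $a_0,\dots,a_g$, disjoint except at their ends, such that exactly $i$ holes lie to the left of $a_i$. For $i\ne j$, the arcs $a_i$ and $a_j$ form a nonseparating simple closed curve $\beta_{ij}$.

For $X\in\Irr\cald$, let $U_i^X$ be the operator of the cylinder over the surface in which an $X$-colored ribbon runs along $a_i$ and ends at the two chosen points of the outgoing surface. We frame the ribbon by the constant horizontal vector along the row. Then $(U_j^X)^\ast U_i^X$ adds a closed ribbon. Its projection along the framing vector is an embedded circle, so its self-linking number in the thickened disc is zero. The same is true of a planar curve with the surface framing. Therefore $(U_j^X)^\ast U_i^X=W_X(\beta_{ij})$ for $i\neq j$, and $(U_i^X)^\ast U_i^X=d_X$. We obtain
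\begin{align*}
(g+1)^2\lVert\psi\rVert^2&\le\sum_Xd_X\Bigl\lVert\sum_{i=0}^gU_i^X\psi\Bigr\rVert^2\\
&=\dim\cald\,\Bigl((g+1)\lVert\psi\rVert^2+\sum_{i\ne j}\lVert\Pi(\beta_{ij})\psi\rVert^2\Bigr)=(g+1)\dim\cald\,\lVert\psi\rVert^2,
\end{align*}
where the inequality keeps only the term $X=\one$. Since $g+1>\dim\cald$, we get $\psi=0$.
\end{proof}

The objects $R_g$ have finite length, so the maps in the lemma are isomorphisms for large $g$. Their direct limit $R$ is a commutative algebra in $\cald$, possibly zero, and $R_g\cong R$ for large $g$. Let $\tau:F\to R$ be the canonical morphism. Then $\tau u$ is the unit, $\tau^{(g)}$ is $\Mod_{g,1}$-invariant, and $\tau^{(g)}$ is an epimorphism for large $g$. Let $t_X\in\End_R(X\otimes R)$ correspond to $\tau$.

\begin{lem}
\label{lem_arch}
The family $t$ has the following properties.
\begin{enumerate}
\item We have $t_\one=\id$, and $t_X=0$ for every simple $X$ with $\theta_X\ne1$.
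\item In the monoidal category of free $R$-modules,
\[
t_{X\otimes Y}(\id_X\otimes t_Y)=t_X\otimes t_Y=(\id_X\otimes t_Y)t_{X\otimes Y}.
\]
\item Each $t_X$ is an idempotent, and $t_Yf=ft_X$ for every module map $f:X\otimes R\to Y\otimes R$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (1) holds because $\tau u$ is the unit and $\tau$ is invariant under the twist on a leg.

For (2) we use the following pictures. Take a cube and drill $g$ small unknotted tunnels with both ends on the bottom face. We call them \emph{arches}. The result is a handlebody, whose marked disc we take to be the union of the other five faces. Consider a ribbon graph which enters through the back face with color $X$ and leaves through the front face with color $Y$. After an identification with $H_g$, it gives a morphism $X\to Y\otimes F^{\otimes g}$. Composing with $\tau^{(g)}$, we get a module map $X\otimes R\to Y\otimes R$. By (Q2), this map depends only on the diffeomorphism type of the handlebody and the graph relative to the marked disc.

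Cutting off an arch by a hemisphere replaces it with an $F$-colored leg ending on the bottom face. Hence stacking cubes corresponds to the composition of module maps, and placing them side by side corresponds to their tensor product. Here the tensor product is taken with the convention that $R$ passes below the other strands. The map $t_X$ is represented by a straight strand passing under one arch.

Both outer terms in (2) consist of two parallel strands $X$ and $Y$, with one arch over both and a second arch over $Y$. Slide the right foot of the first arch along the second arch, from the right foot of the latter to its left foot. This slide avoids the strands and the marked disc, and afterwards the first arch passes over $X$ only. The resulting picture represents $t_X\otimes t_Y$, which proves (2).

Putting $X=\one$ in (2) shows that $t_Y$ is an idempotent. For large $g$, the map $f$ lifts to a morphism $X\to Y\otimes F^{\otimes g}$, and $F$ is a quotient of $W^\ast\otimes W$ for $W=\bigoplus_{X\in\Irr\cald}X$. Apply \eqref{eq_tau} to the $g$ factors in turn, starting from the right. This writes $f$ as a composite of morphisms of $\cald$ and of maps of the form $\id_U\otimes t_W$. The family $t$ commutes with the former by naturality and with the latter by (2).
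\end{proof}

\begin{lem}
\label{lem_etale}
The algebra $R$ is \'etale.
\end{lem}

\begin{proof}
Let $N$ be as in Theorem \ref{thm_cst}, and let $\varphi:R\to R/N\to R$ be the projection followed by an algebra section. Then $t'_X=(\id_X\otimes\varphi)t_X$ is an idempotent in $\End_R(X\otimes R)$. The difference $t_X-t'_X$ lies in the nilpotent ideal $\Hom(X,X\otimes N)$. The two idempotents commute by Lemma \ref{lem_arch}(3), so $(t_X-t_X')^3=t_X-t_X'$ and hence $t_X=t_X'$. This means $\varphi\tau=\tau$. Since $\tau$ generates $R$, we get $\varphi=\id$ and $N=0$.
\end{proof}

\begin{prop}
\label{prop_span}
Let $\cald$ be an anomaly-free unitary modular category. For all sufficiently large $g$, every $\Mod_g$-invariant functional on $V_g(\cald)$ is a linear combination of the functionals $w_L$ of the Lagrangian algebras $L$ in $\cald$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_etale}, $R$ is a direct sum of connected \'etale algebras $A$. Take $g$ with $R_g\cong R$. Then the invariant functionals are spanned by the composites
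\[
V_g(\cald)\to\Hom(\one,R)\to\Hom(\one,A)=\mathbb{C}.
\]
Fix a summand $A$. It suffices to find a Lagrangian algebra $L\supset A$ such that $F\to R\to A\to L$ is $\tau_L$.

We keep the notation $\tau$ and $t$ for the images over $A$. By Lemma \ref{lem_arch}(3), $t$ extends to an idempotent endomorphism of the identity functor of $\cald_A$. Let $\cale\subset\cald_A$ be the full subcategory on which it is the identity. It contains $A$. It is closed under tensor products, since the image of $t_X\otimes t_Y$ lies in that of $t_{X\otimes Y}$ by Lemma \ref{lem_arch}(2). Thus $\cale$ is a fusion subcategory.

Let $M\in\cale$, and let $X\in\Irr\cald$ occur in $M$. There is a nonzero module map $X\otimes A\to M$, so $t_X\ne0$ and therefore $\theta_X=1$. Thus $\theta_M=\id$. Since also $\theta_A=\id$, the double braiding on $M\otimes A$ equals $\theta_{M\otimes A}$, and the action $M\otimes A\to M$ is invariant under it by naturality. So $M$ is local. We conclude that $\cale$ is a fusion subcategory of $\cald^0_A$ with trivial twist and positive dimensions. It is therefore Tannakian \cite[Section 9.9]{EGNO}.

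Let $L$ be the regular algebra of $\cale$. It is a connected \'etale algebra in $\cald$ containing $A$, and $M\otimes_AL$ is a multiple of $L$ for every $M\in\cale$. After extension to $L$, the image of $t_X$ is thus a sum of $r_X$ copies of $L$, where
\[
r_X\le\dim\Hom_L(X\otimes L,L)=\dim\Hom(X,L).
\]
By \eqref{eq_tau}, the number $\tau[X]$ is the trace of $t_X$, which is $r_X$. The invariance $\tau Su=\tau u=1$ now gives
\[
\delta=\sum_Xd_Xr_X\le\sum_Xd_X\dim\Hom(X,L)=d_L\le\delta .
\]
Hence $L$ is Lagrangian, and the image of $t_X$ is the whole $L$-isotypic component of $X\otimes L$. Thus $t_X=q_X$, as required.
\end{proof}

\section{Closed images}
\label{sec_image}

In this section $\calb$ is a simple unitary modular category, and we write $V_g=V_g(\calb)$.

\subsection{Primitive vectors and symmetries}

We begin with the space on which density will hold and with the expected upper bound for the image.

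Let $\widehat\Gamma$ be the group of isomorphism classes of linear or conjugate-linear braided autoequivalences of $\calb$, and let $\Gamma\subset\widehat\Gamma$ be the subgroup of linear ones. These groups are finite by Ocneanu rigidity \cite[Section 9.1]{EGNO}. Every monoidal equivalence between unitary fusion categories is isomorphic to a unitary one \cite{Re}. So $\widehat\Gamma$ acts on $V_g$, by recoloring ribbon graphs, through unitary and antiunitary operators. We call $\calb$ \emph{chiral} if $\widehat\Gamma=\Gamma$. If $\calb$ is not chiral, then $\xi(\calb)=\pm1$.

\begin{defi}
The \emph{primitive part} of $V_g$ is $P_g=\bigcap_{A\neq\one}\ker\res_A$, where $A$ runs over the nontrivial connected \'etale algebras in $\calb$. Thus $P_g=V_g$ if $\calb$ is completely anisotropic.
\end{defi}

The space $P_g$ is invariant under $\Mod_g$ by Lemma \ref{lem_res}. It is invariant under $\widehat\Gamma$ because this group permutes the algebras $A$.

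\begin{defi}
Let $G_g\subset U(P_g)$ be the closure of the group generated by the Reshetikhin--Turaev operators of the mapping classes. Let $C_g\subset U(P_g)$ be the centralizer of $\widehat\Gamma$.
\end{defi}

The operators of mapping classes are defined up to powers of $\xi(\calb)$, and they commute with $\widehat\Gamma$ by functoriality. Hence $G_g\subset C_g$.

To describe $C_g$, write $P_g=\bigoplus_{\pi\in\Irr\Gamma}\pi\otimes P_{g,\pi}$. If $\calb$ is chiral, then $C_g=\prod_\pi U(P_{g,\pi})$. Otherwise fix $J\in\widehat\Gamma\setminus\Gamma$. It permutes the isotypic components by an involution $\pi\mapsto\pi'$. A pair $\pi\ne\pi'$ contributes one factor $U(P_{g,\pi})$ to $C_g$. If $\pi=\pi'$, then $J$ induces an antiunitary operator on $P_{g,\pi}$. Its square is a scalar because $J^2\in\Gamma$, and so it is $1$ or $-1$. The corresponding factor of $C_g$ is an orthogonal or a compact symplectic group, respectively.

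\begin{prop}
\label{prop_dim}
For every $\pi\in\Irr\Gamma$, we have
\[
\dim P_{g,\pi}\sim\frac{\dim\pi}{\lvert\Gamma\rvert}(\dim\calb)^{g-1}\qquad(g\to\infty).
\]
In particular $\dim P_g/\dim V_g\to1$.
\end{prop}

\begin{proof}
The Verlinde formula reads $\dim V_g(\cald)=\sum_X(\delta_\cald/d_X)^{2g-2}$. Since $\calb$ has no nontrivial invertible object, $\dim V_g\sim(\dim\calb)^{g-1}$. The codimension of $P_g$ is at most $\sum_{A\ne\one}\dim V_g(\calb_A^0)=o(\dim V_g)$. It remains to show that the multiplicity of $\pi$ in $V_g$ is asymptotically proportional to $\dim\pi$.

The identity functor of $\calb$ has no nontrivial monoidal automorphism, so $\Gamma$ acts on $\calb$. By its universal property, $F$ is an object of the equivariantization $\calb^\Gamma$, and the multiplicity in question is that of $\pi\in\Rep\Gamma\subset\calb^\Gamma$ in $F^{\otimes g}$. Since $F$ contains the unit, its fusion matrix on the fusion subcategory that it generates is primitive. By the Perron--Frobenius theorem, it suffices to show that this subcategory contains $\Rep\Gamma$.

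Its intersection with $\Rep\Gamma$ is $\Rep(\Gamma/N)$, where $N$ is the subgroup acting trivially on all the spaces $V_g$. Let $\mathcal{S}$ be the fusion subcategory of $\calb^N$ generated by $F$. For $Y,Y'\in\mathcal S$, the object $Y^\ast\otimes Y'$ is a summand of a sum of powers of $F$, so $N$ acts trivially on $\Hom_\calb(Y,Y')$. Thus the forgetful functor $\mathcal S\to\calb$ is fully faithful. Its image contains $F$, which is not a multiple of $\one$ because $\calb$ is not pointed. By simplicity the functor is an equivalence. Its inverse provides a monoidal isomorphism $\gamma\cong\id$ for every $\gamma\in N$. Hence $N=1$.
\end{proof}

\subsection{The density theorem}

We now compare the invariant tensors of $G_g$ and $C_g$ and prove the main result.

\begin{lem}
\label{lem_pairing}
Let $\calb_1,\dots,\calb_m$ be simple, and let $L$ be a Lagrangian algebra in $\calb_1\boxtimes\dots\boxtimes\calb_m$ with $L\cap\calb_i=\one$ for all $i$. Then the indices can be partitioned into pairs $\{i,j\}$ so that $L$ is the product of algebras $(\id\boxtimes\phi_{ij})(\Theta_{\calb_i})$ for braided equivalences $\phi_{ij}:\overline{\calb_i}\to\calb_j$.
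\end{lem}

\begin{proof}
For a set $I$ of indices put $\calb_I=\boxtimes_{i\in I}\calb_i$. Choose a minimal $I$ with $L_I=L\cap\calb_I\neq\one$, and choose $i\in I$. Then $\lvert I\rvert\ge2$, and $L_I$ meets both $\calb_i$ and $\calb_{I\setminus\{i\}}$ trivially. By Theorem \ref{thm_dno} and the simplicity of $\calb_i$, the algebra $L_I$ comes from a braided equivalence of $\overline{\calb_i}$ with a fusion subcategory $\cale\subset\calb_{I\setminus\{i\}}$.

Take a simple object $Y=\boxtimes_jY_j\ne\one$ of $\cale$ and an index $j$ with $Y_j\neq\one$. The object $Y\otimes Y^\ast$ contains $Y_j\otimes Y_j^\ast\in\calb_j$, which is not a multiple of $\one$ because $Y_j$ is not invertible. Thus $\cale\cap\calb_j\ne\mathrm{Vec}$. Both categories are simple, so $\cale=\calb_j$. It follows that $I=\{i,j\}$ and that $L_I$ has the required form.

In particular $L_I$ is Lagrangian in $\calb_I$. Theorem \ref{thm_dno}, applied to $\calb_I$ and the product of the remaining factors, gives $L\cong L_I\boxtimes L'$ with $L'$ Lagrangian. We finish by induction on $m$.
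\end{proof}

\begin{prop}
\label{prop_moments}
For each $k\ge1$ and all sufficiently large $g$, the groups $G_g$ and $C_g$ have the same invariant functionals on $P_g^{\otimes k}\otimes\overline{P_g}{}^{\otimes k}$.
\end{prop}

\begin{proof}
Put $\cald=\calb^{\boxtimes k}\boxtimes\overline\calb{}^{\boxtimes k}$. A $G_g$-invariant functional extends, by orthogonal projection, to a $\Mod_g$-invariant functional on $V_g(\cald)=V_g^{\otimes k}\otimes\overline{V_g}{}^{\otimes k}$. By Proposition \ref{prop_span}, it is enough to show that the restriction of every $w_L$ is $C_g$-invariant.

Suppose that $L$ meets one of the $2k$ factors in an algebra $A\ne\one$. Then $w_L$ factors through $\res_A$ on that factor by Lemma \ref{lem_res}, so its restriction is zero. Otherwise Lemmata \ref{lem_pairing} and \ref{lem_lr} show that $w_L$ is a product of pairings between the factors. Each pairing is of the form
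\[
x\otimes\overline y\mapsto\langle x,\gamma y\rangle\quad(\gamma\in\Gamma)\qquad\text{or}\qquad x\otimes y\mapsto\langle x,Jy\rangle\quad(J\in\widehat\Gamma\setminus\Gamma),
\]
or is the complex conjugate of such a form. All of them are $C_g$-invariant.
\end{proof}

\begin{prop}
\label{prop_infinite}
For every $\pi\in\Irr\Gamma$ and all sufficiently large $g$, the image of $G_g$ in $PU(P_{g,\pi})$ is infinite.
\end{prop}

\begin{proof}
Let $\chi_g(f)=\lvert\Tr(f|_{P_{g,\pi}})\rvert^2$ be the character of $\End P_{g,\pi}$. By Proposition \ref{prop_moments}, its $k$-th moments with respect to the Haar measures of $G_g$ and $C_g$ agree for large $g$. The group $C_g$ acts on $P_{g,\pi}$ as a full unitary, orthogonal or symplectic group, and $\dim P_{g,\pi}\to\infty$ by Proposition \ref{prop_dim}. By classical invariant theory, the $k$-th moment is eventually $k!$ in the first case and $(2k-1)!!$ in the other two. These are the moments of the squared modulus of a standard complex or real Gaussian variable, and they determine its law. Hence $\chi_g$, as a random variable on $G_g$, converges in distribution to a law without atoms.

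The modular category $\calb$ is defined over a number field $K$ \cite{DHW}. We enlarge $K$ so that $\delta_\calb$, the finitely many algebras $A$ and their simple modules, the action of $\Gamma$ on $\calb$, and the irreducible representations of $\Gamma$ are all defined over $K$. Then the representation of $\Mod_g$ on $\End P_{g,\pi}$ is defined over $K$ for every $g$.

Suppose that the image $Q_g$ of $G_g$ in $PU(P_{g,\pi})$ is finite for infinitely many $g$. For these $g$, the function $\chi_g$ is a character of the finite quotient $Q_g$ of $\Mod_g$, so its values are algebraic integers in $K$. Each value is the squared modulus of a sum of roots of unity, so all its Galois conjugates are nonnegative. For large $g$ the mean of $\chi_g$ is $1$, and hence the mean of $\Tr_{K/\mathbb{Q}}\chi_g$ is $[K:\mathbb{Q}]$. By Markov's inequality, with probability at least $1/2$ the value of $\chi_g$ is a totally nonnegative integer of $K$ with trace at most $2[K:\mathbb{Q}]$. These integers form a finite set independent of $g$. This contradicts the convergence to a law without atoms.
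\end{proof}

\begin{thm}
\label{thm_main}
Let $\calb$ be a simple unitary modular category. For all sufficiently large $g$, we have
\[
[C_g^\circ,C_g^\circ]\subset G_g\subset C_g .
\]
In particular $G_g\supset\prod_{\pi\in\Irr\Gamma}SU(P_{g,\pi})$ if $\calb$ is chiral. If moreover $\calb$ is completely anisotropic and $\Gamma=1$, then $\Mod_g$ has dense image in $PU(V_g)$.
\end{thm}

\begin{proof}
Let $\mathfrak{g}\subset\mathfrak{c}\subset\End P_g$ be the complexified Lie algebras of $G_g\subset C_g$. The orthogonal projection of $\End P_g$ onto $\mathfrak g$ commutes with $G_g$. By Proposition \ref{prop_moments} with $k=2$, it commutes with $C_g$. Thus $\mathfrak g$ is an ideal of the reductive Lie algebra $\mathfrak c$.

By Proposition \ref{prop_dim}, for large $g$ each classical factor of $C_g$ contributes exactly one simple ideal to $\mathfrak c$. The projection of $\mathfrak g$ to each of these ideals is nonzero by Proposition \ref{prop_infinite}. An ideal with nonzero projection to a simple ideal contains it. Therefore $\mathfrak g\supset[\mathfrak c,\mathfrak c]$.
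\end{proof}

\begin{thm}
\label{thm_joint}
Let $\calb_1,\dots,\calb_r$ be simple, and suppose that $\calb_i$ is braided equivalent to neither $\calb_j$ nor $\overline{\calb_j}$ for $i\ne j$. Write $P_{g}^i$ and $C_{g}^i$ for the corresponding spaces and groups. For all sufficiently large $g$, the closed subgroup of $\prod_iU(P_g^i)$ generated by the simultaneous actions of the mapping classes contains $\prod_i[(C_g^i)^\circ,(C_g^i)^\circ]$.
\end{thm}

\begin{proof}
Let $\mathfrak g\subset\bigoplus_i\End P_g^i$ be its complexified Lie algebra. The $(i,j)$ block of the orthogonal projection onto $\mathfrak g$ is an invariant tensor for $\calb_i\boxtimes\overline{\calb_i}\boxtimes\calb_j\boxtimes\overline{\calb_j}$. As in Proposition \ref{prop_moments}, it is a combination of products of pairings. By assumption no pairing joins factors with different indices. Hence the projection commutes with $\prod_iC_g^i$, and $\mathfrak g$ is an ideal in the complexified Lie algebra of this group. By Theorem \ref{thm_main} it projects onto every simple ideal, so it contains all of them.
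\end{proof}

\subsection{Quantum groups and random 3-manifolds}

We end with two applications. For a simple Lie algebra $\mathfrak s$ and a level $k$, let $\mathcal{C}(\mathfrak s,k)$ be the associated unitary modular category. Let $\calb(\mathfrak s,k)$ be its subcategory of highest weights in the root lattice. This subcategory is modular, for instance, for $\mathfrak s=\mathfrak{sl}_N$ with $\gcd(N,k)=1$, and at every level in types $G_2$, $F_4$ and $E_8$.

\begin{cor}
\label{cor_wzw}
For every $\mathfrak s$ there is $k_0$ with the following property. If $k\ge k_0$ and $\calb=\calb(\mathfrak s,k)$ is modular, then for all sufficiently large $g$ the closed image of $\Mod_g$ on $V_g(\calb)$ contains
\[
\prod_{\pi\in\Irr\Gamma}SU\bigl(\Hom_\Gamma(\pi,V_g(\calb))\bigr).
\]
\end{cor}

\begin{proof}
Let $k\ge3$. The centralizer of $\calb$ is the pointed part of $\mathcal C(\mathfrak s,k)$. Since $\calb$ is modular, $\mathcal C(\mathfrak s,k)$ is the Deligne product of these two subcategories. By Sawin's classification \cite{Sa}, every fusion subcategory of $\mathcal C(\mathfrak s,k)$ is pointed or contains $\calb$. Thus $\calb$ is simple.

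Gannon \cite{Ga} proved that for all but finitely many $k$, every connected \'etale algebra in $\mathcal C(\mathfrak s,k)$ is a sum of invertible objects. For these levels $\calb$ is completely anisotropic.

Finally, $\xi(\mathcal C(\mathfrak s,k))=e^{2\pi ic/8}$ with $c=k\dim\mathfrak s/(k+h^\vee)$, while $\xi^8=1$ for a pointed modular category. For large $k$ the number $c$ is not an integer. Then $\xi(\calb)\neq\pm1$, so $\calb$ is chiral. Theorem \ref{thm_main} applies.
\end{proof}

\begin{rem}
The braided autoequivalences of $\mathcal C(\mathfrak s,k)$ in types $A$, $B$, $C$ and $G$ were determined by Edie-Michell \cite{EM}. In type $G_2$ there are no nontrivial ones for $k\neq4$. So at every large level the $G_2$ representation has dense image in $PU(V_g)$ for all large $g$.
\end{rem}

For $f\in\Mod_g$, let $M_f$ be the 3-manifold obtained by gluing two handlebodies along $f$. Let $Z_\calb(M_f)$ be its Reshetikhin--Turaev invariant, normalized by $Z_\calb(S^3)=\delta_\calb^{-1}$. Following \cite{DT}, let $f_n$ be the $n$-th step of the random walk on $\Mod_g$ for a finite symmetric generating set containing the identity.

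\begin{cor}
\label{cor_gauss}
Let $\calb$ be simple and completely anisotropic. Let first $n\to\infty$ and then $g\to\infty$. Then $\lvert Z_\calb(M_{f_n})\rvert^2$ converges in distribution to $\lvert\Gamma\rvert\,\lvert\mathcal N\rvert^2$. Here $\mathcal N$ is a standard complex Gaussian variable if $\calb$ is chiral, and a standard real Gaussian variable otherwise.
\end{cor}

\begin{proof}
We follow the argument of \cite{DW}. The unit vector $h=u^{\otimes g}$ is fixed by $\widehat\Gamma$, and
\[
\lvert Z_\calb(M_f)\rvert^2=(\dim\calb)^{g-1}\lvert\langle fh,h\rangle\rvert^2 .
\]
By the Kawada--It\^o theorem, the walk equidistributes in the image of $G_g$ in $PU(V_g)$. Let $f\in G_g$ be Haar distributed. By Theorem \ref{thm_main}, for large $g$ the vector $fh$ is uniformly distributed on the unit sphere of $V_g^\Gamma$ if $\calb$ is chiral, and on that of its real form $V_g^{\widehat\Gamma}$ otherwise. Hence $\dim V_g^\Gamma\cdot\lvert\langle fh,h\rangle\rvert^2$ converges in distribution to $\lvert\mathcal N\rvert^2$. By Proposition \ref{prop_dim}, we have $(\dim\calb)^{g-1}/\dim V_g^\Gamma\to\lvert\Gamma\rvert$.
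\end{proof}

\begin{thebibliography}{DMNO}
\bibitem[AF]{AF} J. E. Andersen and J. Fjelstad, Reducibility of quantum representations of mapping class groups, \emph{Lett. Math. Phys.} 91 (2010).
\bibitem[Ba]{Ba} A. Barbar, Automorphism-weighted ensembles from TQFT gravity, preprint (2025).
\bibitem[CGGH]{CGGH} S. Carpi, T. Gaudio, L. Giorgetti and R. Hillier, Haploid algebras in $C^\ast$-tensor categories and the Schellekens list, \emph{Comm. Math. Phys.} 402 (2023).
\bibitem[CST]{CST} K. Coulembier, M. Stroi\'nski and D. Tubbenhauer, Simple algebras and exact module categories, arXiv:2501.06629.
\bibitem[DHW]{DHW} O. Davidovich, T. Hagge and Z. Wang, On arithmetic modular categories, arXiv:1305.2229.
\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, The Witt group of non-degenerate braided fusion categories, \emph{J. Reine Angew. Math.} 677 (2013).
\bibitem[DNO]{DNO} A. Davydov, D. Nikshych and V. Ostrik, On the structure of the Witt group of braided fusion categories, \emph{Selecta Math.} 19 (2013).
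\bibitem[DSS]{DSS} C. Douglas, C. Schommer-Pries and N. Snyder, Dualizable tensor categories, \emph{Mem. Amer. Math. Soc.} 268 (2020).
\bibitem[DT]{DT} N. Dunfield and W. Thurston, Finite covers of random 3-manifolds, \emph{Invent. Math.} 166 (2006).
\bibitem[DW]{DW} N. Dunfield and H. Wong, Quantum invariants of random 3-manifolds, \emph{Algebr. Geom. Topol.} 11 (2011).
\bibitem[DS]{DS} A. Dymarsky and A. Shapere, TQFT gravity and ensemble holography, \emph{J. High Energy Phys.} (2025).
\bibitem[EM]{EM} C. Edie-Michell, Auto-equivalences of the modular tensor categories of type $A$, $B$, $C$ and $G$, \emph{Adv. Math.} 402 (2022).
\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh and C. Westerland, Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields, \emph{Ann. of Math.} 183 (2016).
\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor Categories}, Amer. Math. Soc., 2015.
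\bibitem[FLW]{FLW} M. Freedman, M. Larsen and Z. Wang, The two-eigenvalue problem and density of Jones representation of braid groups, \emph{Comm. Math. Phys.} 228 (2002).
\bibitem[FS]{FS} J. Fuchs and C. Schweigert, Consistent systems of correlators in non-semisimple conformal field theory, \emph{Adv. Math.} 307 (2017).
\bibitem[Fu]{Fu} L. Funar, On the TQFT representations of the mapping class groups, \emph{Pacific J. Math.} 188 (1999).
\bibitem[Ga]{Ga} T. Gannon, Exotic quantum subgroups and extensions of affine Lie algebra VOAs, part I, arXiv:2301.07287.
\bibitem[GT]{GT} R. Guralnick and P. H. Tiep, Decompositions of small tensor powers and Larsen's conjecture, \emph{Represent. Theory} 9 (2005).
\bibitem[Ka]{Ka} N. Katz, Larsen's alternative, moments, and the monodromy of Lefschetz pencils, in \emph{Contributions to Automorphic Forms, Geometry, and Number Theory}, Johns Hopkins Univ. Press, 2004.
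\bibitem[KO]{KO} A. Kirillov, Jr. and V. Ostrik, On a $q$-analogue of the McKay correspondence and the ADE classification of $\mathfrak{sl}_2$ conformal field theories, \emph{Adv. Math.} 171 (2002).
\bibitem[KR]{KR} L. Kong and I. Runkel, Cardy algebras and sewing constraints, I, \emph{Comm. Math. Phys.} 292 (2009).
\bibitem[LW]{LW} M. Larsen and Z. Wang, Density of the $SO(3)$ TQFT representation of mapping class groups, \emph{Comm. Math. Phys.} 260 (2005).
\bibitem[LiR]{LiR} E. Li and Y. Ruan, Generalized property F for weakly group-theoretical modular fusion categories, arXiv:2610.05177.
\bibitem[LR]{LR} R. Longo and K.-H. Rehren, Nets of subfactors, \emph{Rev. Math. Phys.} 7 (1995).
\bibitem[Ly]{Ly} V. Lyubashenko, Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity, \emph{Comm. Math. Phys.} 172 (1995).
\bibitem[NRS]{NRS} G. Nebe, E. Rains and N. Sloane, \emph{Self-Dual Codes and Invariant Theory}, Springer, 2006.
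\bibitem[Re]{Re} D. Reutter, Uniqueness of unitary structure for unitarizable fusion categories, \emph{Comm. Math. Phys.} 397 (2023).
\bibitem[Ro]{Ro} J. Roberts, Irreducibility of some quantum representations of mapping class groups, \emph{J. Knot Theory Ramifications} 10 (2001).
\bibitem[RR]{RR} I. Romaidis and I. Runkel, Mapping class group representations and Morita classes of algebras, \emph{Quantum Topol.} 14 (2023).
\bibitem[Sa]{Sa} S. Sawin, Closed subsets of the Weyl alcove and TQFTs, \emph{Pacific J. Math.} 228 (2006).
\bibitem[Tu]{Tu} V. Turaev, \emph{Quantum Invariants of Knots and 3-Manifolds}, de Gruyter, 1994.
\end{thebibliography}

\end{document}
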